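\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Negatively curved manifolds that fiber over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed five-manifold of negative sectional curvature which fibers over the circle. In every odd dimension we construct a closed nonpositively curved manifold with hyperbolic fundamental group which fibers over the circle. The examples are irregular versions of the branched covers of Gromov and Thurston.
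\end{abstract}

\maketitle

\section{Introduction}

In dimension three, negative curvature and fibrations over the circle are closely linked. Thurston proved that the mapping torus of a pseudo-Anosov map is hyperbolic \cite{Th98}, and Agol proved that every closed hyperbolic three-manifold has a finite cover of this form \cite{Ag13}. A closed negatively curved four-manifold has positive Euler characteristic and cannot fiber over the circle. It has been a long-standing question whether a closed negatively curved manifold of any dimension greater than three can do so.

Branched covers are the classical source of negatively curved manifolds which are not locally symmetric. Gromov and Thurston \cite{GT87} used cyclic covers of hyperbolic manifolds, branched along totally geodesic submanifolds of codimension two. Fine and Premoselli \cite{FP20} in dimension four, and Hamenst\"adt and J\"ackel \cite{HJ24} in all dimensions $n\geq4$, showed that some of these covers carry negatively curved Einstein metrics; see \cite{Ha26} for a survey. Gromov \cite{Gr87} proposed to obtain a fibered example as a branched cover of the five-torus, but Bestvina found that the fundamental groups of those covers contain $\bbZ^2$ (see \cite{Br99}).

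The main progress since then is due to Italiano, Martelli and Migliorini \cite{IMM23}. They found noncompact hyperbolic five-manifolds of finite volume which fiber, and by coning off the cusps they obtained a hyperbolic group with a subgroup of finite type which is not hyperbolic. The resulting compact space is not a manifold. Filling the cusps with tori gives closed nonpositively curved manifolds which fiber \cite{Fu21}, but these contain flats. Circle-valued Morse functions in even dimensions are studied in \cite{BM22,LP24}.

In this article we answer the question by using branched covers which are far from regular.

\begin{theorem}\label{thm1}
There exists a closed orientable smooth five-manifold $X$ with the following properties.
\begin{enumerate}
\item $X$ admits a Riemannian metric whose curvature operator is negative definite. In particular, its sectional curvature is negative.
\item $X$ is a smooth fiber bundle over the circle.
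\item $X$ is a branched cover of $Y\times S^1$ for a closed hyperbolic four-manifold $Y$.
\end{enumerate}
\end{theorem}

With a weaker curvature condition, the method works in every odd dimension.

\begin{theorem}\label{thm2}
For every odd $n\geq3$ there exists a closed orientable Riemannian $n$-manifold of nonpositive sectional curvature which has Gromov hyperbolic fundamental group and is a smooth fiber bundle over the circle.
\end{theorem}

The manifolds in Theorem \ref{thm2} are branched covers of the $n$-torus, as Gromov envisaged. Their construction also gives closed aspherical manifolds with hyperbolic fundamental group in even dimensions. Unlike \cite{GT87,CD95,O20}, it uses no arithmetic groups. Constructions with this feature were known for pseudomanifolds \cite{JS03}.

A closed aspherical three-manifold whose fundamental group does not contain $\bbZ^2$ is hyperbolic. The fibers of our examples show that not even a coarse version of this survives in dimension four.

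\begin{corollary}\label{cor3}
For every even $n\geq4$ there exists a closed aspherical smooth $n$-manifold $F$ such that $\pi_1(F)$ embeds into a hyperbolic group but is not hyperbolic. Thus $\pi_1(F)$ contains no Baumslag--Solitar subgroup, in particular no $\bbZ^2$, and yet $F$ admits no metric of negative curvature.
\end{corollary}

As far as we know, Theorem \ref{thm1}, Theorem \ref{thm2} for $n\geq5$, and Corollary \ref{cor3} provide the first examples of their kind. Our metrics are neither Einstein nor well pinched, and we leave the following open.

\begin{question}
Can the manifold in Theorem \ref{thm1} be chosen to carry a negatively curved Einstein metric, or a hyperbolic metric? Do the manifolds in Theorem \ref{thm2} admit negatively curved metrics?
\end{question}

\subsection{Sketch of proof}

Let $Y$ be a closed manifold with hyperbolic fundamental group. The product $Y\times S^1$ contains a flat $\gamma\times S^1$ for every geodesic $\gamma$. If $H\subset Y$ is a separating totally geodesic hypersurface, then branching along $H\times\{\mathrm{pt}\}$ destroys the flats for which $\gamma$ crosses $H$. However, when $\gamma$ lies in $H$ the flat can turn around at the branch locus. In a regular cover it then bounces back and forth between two components of this locus forever.

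We take a large finite four-valent graph instead. At each vertex we place a double branched cover of $Y\times[-3,3]$, and we choose the hypersurfaces at different vertices independently at random. A flat now determines an infinite path in the graph. By subgroup separability, we may assume that each geodesic crosses many more of our hypersurfaces than it is parallel to. The paths then form a subcritical branching process, and the Lov\'asz local lemma provides a choice for which all of them have bounded length. This raises the dimension by one and preserves hyperbolicity. Raising the dimension by gluing copies of a product goes back to Gromov's hyperbolization procedures \cite{Gr87,CD95}.

Iterating this step, starting from the circle, we obtain branched covers of tori. In odd dimensions the sum of the coordinates has no critical points, which gives Theorem \ref{thm2}. For Theorem \ref{thm1} we perform one step, starting from an arithmetic hyperbolic four-manifold. The fibration comes from a simultaneous virtual fibering of all the hypersurfaces. Most of the work consists in spreading the negative curvature of the branch locus over the entire manifold.

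\subsection{Structure of the article}
Section \ref{sec:prelim} collects the tools we need. The branched covers are constructed in Section \ref{sec:covers}. Theorem \ref{thm2} and Corollary \ref{cor3} are proved in Section \ref{sec:tori}. In Section \ref{sec:good} we construct the five-manifold and its fibration, and in Section \ref{sec:metric} its metric.

\section{Preliminaries}\label{sec:prelim}

\subsection{Subgroup separability}

A \emph{wall} in a closed manifold $Y$ is a closed embedded hypersurface $H$, possibly disconnected, together with a decomposition $Y=Y^+\cup Y^-$ such that $Y^+\cap Y^-=\partial Y^\pm=H$. The next lemma is a variant of the argument in \cite[Section 3]{HJ24}.

\begin{lem}\label{lem:walls}
Let $\tilde Y$ be the universal cover of a closed locally ${\rm CAT}(0)$ manifold with fundamental group $\Gamma$. Let $\cP$ be a locally finite $\Gamma$-invariant family of convex hypersurfaces in $\tilde Y$ with separable stabilizers, and let $R>0$. Then there are a finite cover $Y$ of $\Gamma\backslash\tilde Y$, walls $H_1,\dots,H_M$ in $Y$, and a labelling $\cP\to\{1,\dots,M\}$ such that the following hold.
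\begin{enumerate}
\item The preimage of $H_i$ in $\tilde Y$ is the union of the hypersurfaces with label $i$.
\item Distinct members of $\cP$ at distance at most $R$ have distinct labels.
\end{enumerate}
These properties pass to finite covers of $Y$.
\end{lem}

\begin{proof}
There are finitely many orbits in $\cP$, and the stabilizer $\Lambda$ of $P\in\cP$ acts cocompactly on $P$. The elements $\gamma\notin\Lambda$ with $d(P,\gamma P)\leq R$ form finitely many double cosets of $\Lambda$. By separability, some finite index subgroup containing $\Lambda$ avoids them. Do this for one $P$ in each orbit and let $\Gamma_0$ be the normal core of the intersection. Label the members of $\cP$ by their $\Gamma_0$-orbits. Then (2) holds, and each orbit projects to an embedded hypersurface of $Y_0=\Gamma_0\backslash\tilde Y$. Let $Y\to Y_0$ be the cover with deck group $H_1(Y_0;\bbZ/2)$. Every class in $H^1(Y_0;\bbZ/2)$ pulls back to zero, so the preimages of these hypersurfaces are walls.
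\end{proof}

Separability holds for stabilizers of hyperplanes in a cocompact hyperbolic lattice \cite{Ber00}. It also holds for the hyperplane subgroups of a compact nonpositively curved cube complex with hyperbolic fundamental group \cite{Ag13,HW08}.

\subsection{Simultaneous virtual fibering}

For a group $G$ and $\alpha\in H^1(G;\bbR)$, the Novikov ring $\widehat{\bbQ G}{}^\alpha$ consists of the formal sums whose support meets each set $\{\alpha\leq{\rm const}\}$ in a finite set. We use the following form of \cite[Theorem 5.2]{Ki20}.

\begin{thm}[Kielak]\label{thm:kielak}
Let $G$ be an infinite finitely generated RFRS group. Let $C_*$ be a finite complex of finitely generated free $\bbQ G$-modules whose $L^2$-Betti numbers vanish. Then there are a finite index subgroup $G'$ and a nonempty open set $U=-U\subset H^1(G';\bbR)$ such that $\widehat{\bbQ G'}{}^\alpha\otimes_{\bbQ G'}C_*$ is acyclic for all $\alpha\in U$.
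\end{thm}

A hyperbolic manifold is \emph{standard arithmetic} if its fundamental group is an arithmetic lattice of simplest type.

\begin{prop}\label{prop:fiber}
Let $Y$ be a closed standard arithmetic hyperbolic four-manifold, and let $H_1,\dots,H_M$ be totally geodesic walls. After passing to a finite cover, there is a class $\alpha\in H^1(Y;\bbZ)$ whose restriction to every $H_i$ is represented by a submersion $H_i\to\bbR/\bbZ$.
\end{prop}

\begin{proof}
By \cite{BHW11,Ag08} we may assume that $G=\pi_1(Y)$ is RFRS. Let $C_*$ be the direct sum of the cellular chain complexes of the preimages of the $H_i$ in $\bbH^4$. Its $L^2$-Betti numbers are sums of those of closed hyperbolic three-manifolds, so they vanish \cite{Lu02}. Take $G'$ and $U$ from Theorem \ref{thm:kielak}, and let $\alpha$ be an integral positive multiple of a rational class in $U$.

Let $\Lambda<G'$ be the fundamental group of a component of the preimage of some $H_i$ in $G'\backslash\bbH^4$. The complex which computes $H_*(\Lambda;\widehat{\bbQ G'}{}^{\pm\alpha})$ is a direct summand of $\widehat{\bbQ G'}{}^{\pm\alpha}\otimes_{\bbQ G'}C_*$. Restricting supports to $\Lambda$ shows that $\widehat{\bbQ\Lambda}{}^{\pm\alpha}$ is a direct summand of the $\bbQ\Lambda$-module $\widehat{\bbQ G'}{}^{\pm\alpha}$. Hence $H_*(\Lambda;\widehat{\bbQ\Lambda}{}^{\pm\alpha})=0$. Vanishing in degree zero gives $\alpha|_\Lambda\neq0$. Vanishing in degree one implies that $\ker\alpha|_\Lambda$ is finitely generated, by Sikorav's theorem \cite[Section 3]{Ki20}. Stallings' fibration theorem \cite{St62} completes the proof.
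\end{proof}

\subsection{The combination theorem}

An action on a tree is \emph{acylindrical} if there is a bound on the lengths of the segments fixed by nontrivial elements.

\begin{thm}[\cite{BF92}, see also \cite{Ka01}]\label{thm:comb}
Consider a finite graph of hyperbolic groups whose edge groups are quasiconvex in the adjacent vertex groups. If the action on the Bass--Serre tree is acylindrical, then the fundamental group is hyperbolic.
\end{thm}

\subsection{Curvature formulas}

We normalize the curvature operator so that its value on a unit decomposable bivector is the sectional curvature.

Let $(Y,g)$ be hyperbolic. On an open subset of $Y\times\bbR$, consider a function $u$ and a $t$-dependent symmetric two-tensor $k$ on $Y$. Denote $t$-derivatives by primes and put
\[
\cC(k,u)=k''+\Hess_Yu .
\]

\begin{lem}\label{lem:var}
If $\cC(k,u)$ is positive definite on a compact set, then for all small $\epsilon>0$ the metric $(1+\epsilon u)^2dt^2+g+2\epsilon k$ has negative definite curvature operator on this set.
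\end{lem}

\begin{proof}
For $\epsilon=0$ the curvature operator is $-1$ on $\Lambda^2TY$ and has kernel $\partial_t\wedge TY$. Its $\epsilon$-derivative, as a quadratic form on the kernel, is $-\cC(k,u)$.
\end{proof}

The following is a direct computation with the Gauss--Codazzi equations for the umbilic leaves $\{b\}\times H$.

\begin{lem}\label{lem:twist}
Let $(B,g_B)$ be a surface with curvature $K_B$, let $(H,g_H)$ be a Riemannian manifold, and let $F>0$ be a function on $B\times H$. With respect to $\Lambda^2TB\oplus(TB\otimes TH)\oplus\Lambda^2TH$, the curvature operator of $g_B+F^2g_H$ has the diagonal blocks
\[
K_B,\qquad -F^{-1}\Hess_BF\otimes{\rm id},\qquad {\rm Rm}(F^2g_H)-|d_B\log F|^2\,{\rm id}.
\]
The only off-diagonal block couples the last two summands. Its norm is at most a dimensional constant times $|d_Hd_B\log F|$.
\end{lem}

Finally we fix a smoothing of the flat cone of angle $4\pi$. This cone is the $z$-plane with the metric pulled back by $z\mapsto z^2$, and $r=|z|^2$ is the distance to the apex. Choose a smooth nonincreasing function $q$ on $(0,\infty)$ which is positive exactly on $(0,3)$, is a multiple of $1/r$ near $0$, and satisfies $\int_0^3qr\,dr=\frac12$. Let $\omega(r)$ solve $\Delta\omega=q$ with $\omega=0$ for $r\geq3$. Near the apex, $\omega+\frac12\log r$ is an affine function of $r$. Therefore
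\begin{equation}\label{eq:cone}
e^{2\omega}g_{\rm cone}\ \text{ is smooth in $z$ and has negative curvature on $\{r<3\}$.}
\end{equation}
Since $q$ is nonincreasing, $|d\omega/dr|+|d^2\omega/dr^2|\leq Cq$ for $r\geq1$.

\section{Branched covers from labelled graphs}\label{sec:covers}

\subsection{The construction}

Let $H$ be a wall in a closed connected manifold $Y$. Take two copies of $Y\times[-3,3]$, slit them along $Y^-\times\{0\}$, and reglue them crosswise. The result is the double cover of $Y\times[-3,3]$ branched along $H\times\{0\}$. We call it the \emph{block} of $H$. Its boundary consists of four copies of $Y$, the \emph{ports}: two bottom ports $b_1,b_2$ and two top ports $t_1,t_2$. Vertical segments over the interior of $Y^+$ join $b_i$ to $t_i$. Those over the interior of $Y^-$ join $b_i$ to $t_{3-i}$.

Now let $H_1,\dots,H_M$ be walls. Let $V$ be a finite group with generators $a_1,a_2$, and assign a label in $\{1,\dots,M\}$ to every $v\in V$. Write $H_v$ for the corresponding wall and $X_v$ for its block. Glue the port $t_i$ of $X_v$ to the port $b_i$ of $X_{va_i}$ by the identity of $Y$. We obtain a closed connected manifold $X$ and a branched covering
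\[
X\to Y\times\bbR/6\bbZ .
\]
It is ramified along the disjoint union of the submanifolds $H_v\subset X_v$. The smooth structure near $H_v$ is given by the coordinate $z$ with $z^2=x+it$, where $x$ is a collar coordinate of the wall. If $Y$ is orientable, then so is $X$.

\subsection{The choice of labels}

A \emph{path} is a sequence $v_1,\dots,v_\ell$ in $V$, with an entry port and a different exit port in each block, such that the exit port of $v_j$ is glued to the entry port of $v_{j+1}$.

A \emph{pattern} consists of a map $\sigma:\{1,\dots,M\}\to\{+,-,0\}$ and of at most five sets of labels $K_j$, disjoint from $\sigma^{-1}(0)$. A path is \emph{admissible} for the pattern if it connects $b_i$ with $t_i$ in every block whose label has sign $+$, and $b_i$ with $t_{3-i}$ in every block whose label has sign $-$. There is no condition in blocks of sign $0$. A path is \emph{good} if none of its labels has sign $0$ and if it contains a label from each $K_j$.

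\begin{prop}\label{prop:labels}
Let $D\geq1$. Consider a collection of patterns, each of which satisfies $|\sigma^{-1}(0)|\leq D$ and $|K_j|\geq40D$ for all $j$. Then there are a labelled finite group $V$ and a number $\ell$ such that, for every pattern in the collection, every admissible path of length $\ell$ contains a good subpath.
\end{prop}

\begin{proof}
Put $L=40D\leq M$ and $h=\lceil3M/L\rceil\leq4M/L$. Let $\ell=mh$, with $m$ to be chosen. Since free groups are residually finite, there is a group $V$ whose Cayley graph has girth larger than $\ell$. The vertices of a path of length $\ell$ are then distinct. Choose the labels independently and uniformly.

Fix a pattern and put $z=|\sigma^{-1}(0)|/M$. A label of sign $\pm$ allows one exit and a label of sign $0$ allows three. So the expected number of admissible paths of length $h$ with a given entry port is $(1+2z)^h$. Paths without labels of sign $0$ contribute $(1-z)^h$ to this number. Those among them which avoid $K_j$ contribute at most $(1-L/M)^h\leq e^{-3}$. As $hz\leq1/10$, the expected number of admissible paths of length $h$ which are not good is at most
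\[
(1+2z)^h-(1-z)^h+5e^{-3}\leq(e^{1/5}-1)+\tfrac1{10}+\tfrac14<\tfrac35 .
\]

For each pattern and each path of length $\ell$, consider the event that the path is admissible and that none of its $m$ consecutive pieces of length $h$ is good. By independence, the probabilities of these events for a fixed pattern and a fixed entry port sum to at most $(3/5)^m$. Let $N$ be the number of patterns, which is finite. By invariance under left translation, the probabilities of all events involving a given vertex sum to at most $4\ell N(3/5)^m$. Hence the probabilities of all events which share a vertex with a given event sum to at most $4\ell^2N(3/5)^m$. For large $m$ this is less than $1/4$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS16}, with weights equal to twice the probabilities, gives a labelling for which none of the events occurs.
\end{proof}

\section{Branched covers of tori}\label{sec:tori}

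\begin{definition}
A \emph{branched $n$-torus} is a closed connected smooth manifold $Y$ with a smooth map $\pi:Y\to\bbR^n/\bbZ^n$ and with the following property. The unit cube pulls back to a cubulation of $Y$, and on the open star of each vertex $\pi$ is equivalent, up to a permutation of the coordinates of $\bbR^n$, to
\[
\bbC^j\times\bbR^{n-2j}\to\bbR^n,\qquad(z_1,\dots,z_j,x)\mapsto(z_1^2,\dots,z_j^2,x)
\]
for some $j\geq0$ depending on the vertex.
\end{definition}

A branched torus is orientable. Its vertex links are joins of $8$-cycles and $0$-spheres, so the cubical metric is locally ${\rm CAT}(0)$ \cite[II.5]{BH99}. Its hyperplanes are the components of the sets $\{\pi_i=\frac12\}$. Along such a hyperplane, $\pi_i$ is one of the real coordinates of the local model. Finite covers and cubical subdivisions of branched tori are branched tori.

\begin{prop}\label{prop:induction}
If there is a branched $n$-torus with hyperbolic fundamental group, then there is a branched $(n+1)$-torus with hyperbolic fundamental group.
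\end{prop}

\begin{proof}
Let $\tilde Y$ be the universal cover of the given branched torus, and let $\cP$ be its family of hyperplanes. We divide the proof into three steps.

\smallskip\noindent\emph{Step 1: The walls and the patterns.}
Since $\tilde Y$ is hyperbolic, there is $\rho>0$ such that parallel geodesic lines are at distance at most $\rho$. Let $D\geq1$ bound the number of hyperplanes which meet a closed ball of radius $\rho$. Choose $R\geq2\rho$ such that any two points at distance $R$ are strictly separated by at least $40D$ hyperplanes. Let $Y$ and $H_1,\dots,H_M$ be given by Lemma \ref{lem:walls}.

Let $1\neq\gamma\in\pi_1(Y)$. Every closed convex $\gamma$-invariant subset of $\tilde Y$ contains an axis of $\gamma$. Hence $\gamma$ preserves at most $D$ hyperplanes, and
\begin{equation}\label{eq:malnormal}
\text{$\gamma$ does not preserve two distinct hyperplanes with the same label.}
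\end{equation}
An axis of $\gamma$ crosses hyperplanes with at least $40D$ distinct labels. Let $K_1$ be the set of these labels. By convexity, the axis moves arbitrarily far away from a hyperplane it crosses, on both sides. So for $i\in K_1$ the free homotopy class of $\gamma$ is represented neither in $Y_i^+$ nor in $Y_i^-$.

Put $\sigma(i)=0$ if this class is represented in $H_i$. Otherwise it is represented in at most one of $Y_i^\pm$. Let $\sigma(i)$ be the corresponding sign, and put $\sigma(i)=+$ if there is none. This defines the pattern of $\gamma$. Apply Proposition \ref{prop:labels} to all these patterns, and let $X$ be the resulting manifold. After subdividing $Y$ once, the walls are subcomplexes. Branching along a wall combines one real coordinate of the local model with $t$ into a new complex coordinate. Thus $X$ is a branched $(n+1)$-torus.

\smallskip\noindent\emph{Step 2: The blocks.}
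The block of a wall $H$ retracts vertically onto the union of four \emph{halves}, namely two copies of $Y^+$ and two copies of $Y^-$, glued along $H$. Each port maps homeomorphically onto the union of two halves. The ports $b_i,t_i$ share a copy of $Y^+$, and $b_i,t_{3-i}$ share a copy of $Y^-$. The pairs $b_1,b_2$ and $t_1,t_2$ share only $H$.

The fundamental group of the block therefore acts on a bipartite tree. Its vertices are the lifts of the components of $H$ and the lifts of the components of the halves. All stabilizers are identified with quasiconvex subgroups of $\pi_1(Y)$. By \eqref{eq:malnormal}, no nontrivial element fixes two vertices of the first kind. Theorem \ref{thm:comb} shows that the group of the block is hyperbolic. The ports are locally convex, so their groups are quasiconvex subgroups.

Each lift of a port spans a subtree. If this subtree contains a half, then it contains all adjacent lifts of components of $H$. Each lift of a component of $H$ belongs to exactly one lift of each port. Suppose that $\gamma\neq1$ preserves two distinct lifts of ports. Their subtrees intersect, since otherwise $\gamma$ would fix the two endpoints of the segment joining them, and these are vertices of the first kind. In particular, the two ports are different. The intersection of the subtrees is either a single vertex of the first kind or the star of a common half. So the image of $\gamma$ in $\pi_1(Y)$ is represented in $H$, or in the side of $H$ which the two ports share.

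\smallskip\noindent\emph{Step 3: Acylindricity.}
The decomposition of $X$ into blocks is a graph of hyperbolic groups with quasiconvex edge groups. Suppose that $\gamma\neq1$ fixes a segment of length $\ell+1$ in its Bass--Serre tree. The projection $X\to Y$ is injective on the edge groups, so the image of $\gamma$ in $\pi_1(Y)$ is nontrivial. By Step 2, the interior vertices of the segment form a path of length $\ell$ which is admissible for the pattern of this image and has no label in $K_1$. This contradicts Proposition \ref{prop:labels}. By Theorem \ref{thm:comb}, $\pi_1(X)$ is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The circle is a branched $1$-torus. So for every $n$ there is a branched $n$-torus $X$ with hyperbolic fundamental group. In each local model, replace every cone factor by a copy of \eqref{eq:cone}, scaled so that the change takes place within distance $1/10$ of the apex. These replacements agree on overlaps. They define a smooth metric which is locally a product of nonpositively curved surfaces and a Euclidean space.

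If $n$ is odd, then every local model has a real coordinate. The derivative of $\pi_1+\dots+\pi_n:X\to\bbR/\bbZ$ in this direction equals one. Thus this map is a submersion, and hence a fiber bundle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $X$ be the manifold of dimension $n+1$ from Theorem \ref{thm2}, and let $F$ be a component of a fiber. Then $F$ is aspherical and $\pi_1(X)=\pi_1(F)\rtimes\bbZ$. As $\pi_1(X)$ does not contain $\bbZ^2$, the monodromy has infinite order in ${\rm Out}(\pi_1(F))$. If $\pi_1(F)$ were hyperbolic, then it would split nontrivially over a trivial or infinite cyclic subgroup \cite{Pa91,BF95}. The vertex groups have infinite index, so their homology with coefficients in $\bbZ/2$ vanishes in degree $n$. Since $n\geq3$, the Mayer--Vietoris sequence would give $H_n(F;\bbZ/2)=0$, which is absurd.
\end{proof}

\section{Good totally geodesic hypersurfaces}\label{sec:good}

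Let $Y$ be a closed hyperbolic manifold with totally geodesic walls $H_i$. A point $y\in Y$ defines signs $\sigma_y(i)$, where $\sigma_y(i)=0$ if $y\in H_i$, and otherwise $\sigma_y(i)$ is the side which contains $y$. We call a path \emph{$y$-admissible} if it is admissible for these signs. A $y$-admissible path is a \emph{trap} for $y$ if its walls do not contain $y$, and if a lift of $y$ lies in a bounded component of the complement of their preimages in hyperbolic space.

\begin{prop}\label{prop:good}
There are a closed orientable hyperbolic four-manifold $Y$, totally geodesic walls $H_1,\dots,H_M$, a labelled finite group $V$ and a number $\ell$ with the following properties.
\begin{enumerate}
\item For every $y\in Y$, every $y$-admissible path of length $\ell$ contains a trap for $y$.
\item The associated branched cover $X$ of $Y\times\bbR/6\bbZ$ fibers over the circle.
\end{enumerate}
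\end{prop}

\begin{proof}
Let $\Gamma$ be the fundamental group of a closed orientable standard arithmetic hyperbolic four-manifold. The rational hyperplanes form infinitely many locally finite $\Gamma$-orbits $\cP_1,\cP_2,\dots$. By the theorem of Mozes and Shah \cite{MS95} (see also \cite[Section 3]{BFMS21}), there are numbers $N_j$ such that the counting measure of $\cP_j$, divided by $N_j$, converges weakly to the invariant measure on the space of hyperplanes of $\bbH^4$.

Cover a compact fundamental domain by finitely many balls of radius $\eta$. The hyperplanes which meet such a ball have measure $O(\eta)$. Letting $\eta\to0$, we see that the maximal number $D_j$ of members of $\cP_j$ through a point is $o(N_j)$.

Next, cover the fundamental domain by finitely many small closed balls, each contained in the interior of a compact simplex. Choose small open neighborhoods $O_1,\dots,O_5$ of the five hyperplanes bounding such a simplex. Any five hyperplanes, one from each $O_i$, then bound a compact simplex which contains the ball in its interior. For large $j$, each of these finitely many open sets contains at least $40D_j$ members of $\cP_j$.

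Fix such a $j$. Apply Lemma \ref{lem:walls} to $\cP_j$, with $R$ larger than twice the diameter of all these simplices. Then pass to a cover $Y$ as in Proposition \ref{prop:fiber}. For $y\in Y$ consider a lift of $y$, and translate the sets $O_i$ by an element of $\Gamma$ so that they surround it. Let $K_i$ be the set of labels of the members of $\cP_j$ in $O_i$. Together with $\sigma_y$, these sets form a pattern which satisfies the hypotheses of Proposition \ref{prop:labels} with $D=D_j$. An admissible path which is good for this pattern is a trap for $y$. This proves (1).

Let $f:Y\to\bbR/\bbZ$ be a smooth map representing the class $\alpha$ from Proposition \ref{prop:fiber}. For each $v$ there is a smooth function $h_v:Y\to\bbR$ such that $f+h_v$ restricts to a submersion on $H_v$. Let $\zeta$ be a cutoff function with $\zeta(0)=1$ and support in $(-2,2)$. For a large integer $N$ define $\Phi:X\to\bbR/\bbZ$ by
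\[
\Phi=f+\zeta(t)h_v+Nt\qquad\text{on }X_v .
\]
This is a smooth map. Away from the ramification locus we have $\partial_t\Phi>0$. The restriction of $\Phi$ to the ramification locus is a submersion. So $\Phi$ has no critical points, and (2) follows.
\end{proof}

\section{Construction of the negatively curved metric}\label{sec:metric}

Theorem \ref{thm1} follows from Proposition \ref{prop:good} and the next result.

\begin{thm}\label{thm:metric}
If property (1) of Proposition \ref{prop:good} holds, then $X$ admits a smooth metric with negative definite curvature operator.
\end{thm}

Let $g$ be the hyperbolic metric of $Y$. Fix a small $w>0$ such that every wall $H$ has an embedded collar $\{|x|\leq w\}$, on which
\[
g=dx^2+\cosh^2(x)\,g_H .
\]
Within a block, $x$ always refers to the wall of this block. The part of the block over the collar is $B\times H$, where $B$ is the double cover of $\{|x|\leq w,\ |t|\leq3\}$ branched at the origin. We view $B$ as a subset of the flat cone of angle $4\pi$, with polar coordinates $(r,\theta)$. The set $\{x=0\}\subset B$ consists of four \emph{prongs}, one for each port $p$. Their angles $\theta_p$ are the elements of $\pi\bbZ/4\pi\bbZ$.

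Away from the ramification locus, $X$ is locally $Y\times\bbR$. In Section \ref{sec:linear} we find a pair $(k,u)$ with $\cC(k,u)>0$ outside a neighborhood of this locus. In Section \ref{sec:fill} we extend the resulting metric over the neighborhood.

Throughout, $\zeta$ is a smooth even function, nonincreasing on $[0,\infty)$, with $\zeta=1$ on $[-1,1]$ and support in $(-2,2)$.

\subsection{The linear problem}\label{sec:linear}

We proceed in four steps.

\smallskip\noindent\emph{Step 1: Model functions.}
Put $b(\theta)=100-101\,e(\theta)$, where
\[
e(\theta)=\cos^2\tfrac\theta2\cos^2\tfrac\theta4=\tfrac14+\tfrac14\cos\theta+\tfrac38\cos\tfrac\theta2+\tfrac18\cos\tfrac{3\theta}2 .
\]
Then $e_{\theta\theta}+e\leq\frac{11}{16}$, so $b_{\theta\theta}+b>0$. We have $b(0)=-1$ and $b(\pm\pi)=b(2\pi)=100$, and $b_\theta$ vanishes at these points. Moreover
\begin{equation}\label{eq:b}
b(\theta)+2\cos(\min\{|\theta|,\pi\})>0\qquad\text{for }|\theta|\leq2\pi .
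\end{equation}
Indeed, for $|\theta|\leq\pi/3$ this follows from $e\leq1$, with equality only at $0$. For the remaining angles it follows from $e\leq0.94$.

On the part $\{|t|\leq\frac18\}$ of $B$ define
\[
\beta_0=r+r^2,\qquad\beta_p=r\,b(\theta-\theta_p)+r^2\quad\text{for each port }p .
\]
Away from the apex these functions are smooth, their Hessians are at least $2$, and their $x$-derivatives vanish on the prongs. Along each prong, $\beta_0$ and $\beta_p$ increase with $|t|$, except that $\beta_p$ decreases along the prong $p$.

We extend these functions to $B$ so that their second $t$-derivatives have a positive lower bound and their $x$-derivatives vanish on the prongs. We also require that for $|t|\geq1$
\begin{equation}\label{eq:exp}
\beta_p=\lambda e^{-|t|}+\mu\ \text{ on the side of the port }p,\qquad\beta_p=\lambda e^{|t|}+\mu\ \text{ on the other three sides.}
\end{equation}
Here $\lambda>0$ and $\mu$ are constants which depend on the side. The function $\beta_0$ is to have the second form on all four sides. To achieve this, first extend the restrictions to the prongs as functions of $|t|$. Then interpolate between the original functions and these restrictions on $\frac18\leq|t|\leq\frac14$. For small $w$ this preserves strict convexity in $t$.

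\smallskip\noindent\emph{Step 2: A function which is convex in $t$ except inside traps.}
For $y\in Y$ choose a smooth function $a_y\geq0$ on $Y$ with $a_y(y)>1$. We take its support to be a small ball which misses all walls not containing $y$ and lies in the collars of all walls containing $y$. Fix finitely many points $y$ such that the sets $\{a_y>1\}$ cover $Y$.

For each of these points and each $v\in V$ we start a function in the block $X_v$. If $y\in H_v$, we start with $\beta_0$. Otherwise, on each of the two vertical segments over $y$, we start with a function of $t$ which has positive second derivative and equals $e^{|t|}$ for $|t|\geq1$.

We continue this function outwards along the tree of $y$-admissible paths. It leaves each block in the form $\lambda e^{|t|}+\mu$ with $\lambda>0$. So it enters the next block, through a port $p$ say, in the form $\lambda e^6e^{-|t|}+\mu$. If the wall of the new block does not contain $y$, we continue with the same exponential function along the vertical segment. If the wall contains $y$, we continue with a positive multiple of $\beta_p$ plus a constant. This is possible by \eqref{eq:exp}, and the function then leaves through the other three ports.

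We stop as soon as the path has run through a trap for $y$. In the last block of the trap we cut the function off to zero on the interval $1\leq|t|\leq2$ on the exit side. The product of this interval with $\supp a_y$ is called a \emph{sink}. By property (1), the whole tree is finite.

Multiply the function by $a_y$ and push it forward to $X$, adding the contributions of different visits to the same block. Let $\varphi$ be the sum over all choices. It is smooth away from the ramification locus. Every contribution is convex in $t$, except on a sink, where its second $t$-derivative is bounded below. The initial blocks of the trees alone contribute at least $c_0$ to $\varphi''$ everywhere, for some $c_0\in(0,1]$.

In the remainder of Section \ref{sec:linear}, $C$ denotes constants which depend only on the choices made so far.

\smallskip\noindent\emph{Step 3: Compensating the sinks.}
We claim that for every $c\in(0,1)$ there are $s_0>0$ and a smooth pair $(k_1,u_1)$ on $X$, which vanishes on $\{|x|\leq s_0\}$ in every block, such that
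\begin{equation}\label{eq:step3}
\cC(\varphi g+k_1,u_1)\geq(c_0-Cc)\,g-Cc\,\mathbf 1_\Omega\,\frac{dx^2}{x^2}.
\end{equation}
Here $\Omega$ is the union of the sets $\{s_0\leq|x|\leq w/2,\ |t|\leq1/2\}$ in all blocks.

Consider a sink and its trap. The bounded component in the definition of a trap is an open convex polytope $Q\subset\bbH^4$. Its stabilizer is finite and hence trivial, so $Q$ embeds into $Y$. It contains $K=\supp a_y$. All points of $Q$ follow the same path through the trap. This gives an immersion $Q\times I\to X$ which misses the ramification locus, where the interval $I$ has length $6$ for each block of the trap. We work on $Q\times I$ and push the result forward.

Let $x_1,\dots,x_m$ be the distances to the hyperplanes bounding $Q$, and let $d$ be the distance to a fixed point. Put
\[
W=m\,d^2-\sum_j\log\sinh x_j .
\]
This function tends to $+\infty$ at $\partial Q$. Since $\Hess d^2\geq2g$ and $\Hess\log\sinh x_j=g-\coth^2(x_j)\,dx_j^2$, we have
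\[
\Hess W\geq g,\qquad dW^2\leq C\Big(g+\sum_j\frac{dx_j^2}{x_j^2}\Big).
\]
Choose a smooth concave nondecreasing function $\vartheta$ which has slope one on $(-\infty,\max_KW]$, has second derivative at least $-c$, and vanishes near $+\infty$. Then $u_0=\vartheta(W)$ has compact support in $Q$.

For each block $v$ of the trap let $x_v$ be the collar coordinate of its wall. Put $A_v=\alpha_v\,dx_v^2/x_v^2$. Here $0\leq\alpha_v\leq1$ is a smooth function with compact support in $Q\cap\{|x_v|<w/2\}$, equal to one on $\supp u_0\cap\{|x_v|\leq w/4\}$. Wherever $x_j\leq w/4$, we have $x_j=|x_v|$ for the corresponding block. Therefore
\[
\Hess u_0\geq\mathbf 1_Kg-Cc\,g-Cc\sum_vA_v .
\]

Let $0\leq\chi_0\leq1$ be a smooth function on $I$ which equals one on the time interval of the sink and is supported in the $\frac14$-neighborhood of this interval. For each $v$ choose a smooth function $\psi_v$, compactly supported in the interior of $I$, such that $\psi_v''=\chi_0$ outside the interval $\{|t|\leq\frac12\}$ of the block $v$. To find it, take zero before this interval, integrate $\chi_0$ twice from the far end of $I$ after this interval, and interpolate. The functions $\chi_0$ and $\psi_v$ do not depend on $c$. With suitable constants $C_1,C_2$, the pair
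\[
\Big(C_2\,c\sum_v\psi_vA_v,\ C_1\chi_0u_0\Big)
\]
compensates the concavity of the contribution to $\varphi$ on this sink. The remaining errors are $-Cc\,g$, and $-Cc\,A_v$ on the interval $\{|t|\leq\frac12\}$ of the block $v$. Summing over all sinks proves the claim.

\smallskip\noindent\emph{Step 4: The collars.}
Choose a smooth even function $\psi(t)$ with support in $(-3,3)$, such that $\psi''\geq0$ for $|t|\geq\frac12$ and $\psi''\geq1$ for $\frac12\leq|t|\leq2$. Choose a smooth even function $\chi\geq0$ with support in $(-1,1)$ such that $\psi''+\chi\geq1$ on $[-2,2]$. For $0<s\leq s_0/2$ put
\[
R(x)=\frac{C_3\,c\,\zeta(2x/w)}{x^2+s^2},\qquad U(x)=\int_{|x|}^w(\xi-|x|)R(\xi)\,d\xi\quad\text{for }|x|\leq w,
\]
and extend $U$ by zero. The constant $C_3$ is twice the constant in \eqref{eq:step3}. For $x\neq0$ we have $U_{xx}=R$ and $|xU_x|\leq C_3c$. Hence, in each block and for $x\neq0$,
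\begin{equation}\label{eq:bonus}
\cC(R\psi\,dx^2,\chi U)=R\,(\psi''+\chi)\,dx^2+\chi U_x\tanh(x)\,(g-dx^2)\geq\mathbf 1_{\{|t|\leq2\}}R\,dx^2-Cc\,g .
\end{equation}
The first term on the right dominates the last term of \eqref{eq:step3}. The function $\chi U$ is smooth except on $\{x=0,\ |t|<1\}$. We now fix $c$ so small that the sum of all errors of the form $Cc$ is at most $c_0/8$.

It remains to simplify $\varphi g$ near the ramification locus. For small $s$, the only contributions to $\varphi$ on $\{|x|\leq2s\}$ come from points $y$ on the wall $H$ of the block. They have the form $a_y(x,\cdot)(\lambda\beta_p+\mu)$ with $\lambda>0$, where $p$ is a port or $0$. In each of them replace the coefficient $a_y(x,\cdot)$ by
\[
a_y(x,\cdot)+\zeta(t)\zeta(x/s)\big(a_y(0,\cdot)-a_y(x,\cdot)\big),
\]
and call the resulting function $\phi$. The new coefficients are nonnegative and differ from the old ones by $O(s)$. Their $t$-derivatives are $O(s)$ and are supported in $1\leq|t|\leq2$. So $\phi''\geq c_0/2$ on $\{|x|\leq2s\}$ if $s$ is small. Finally, define in every block
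\[
k=\phi\,\big(g-\zeta(t)\zeta(x/s)\,dx^2\big)+k_1+R\psi\,dx^2,\qquad u=u_1+\chi U .
\]
Let $Z$ be the union of the sets $\{|x|<s,\ |t|<1\}$ in all blocks. The pair $(k,u)$ is smooth near $X\setminus Z$. On $\{|x|\leq2s,\ |t|\leq2\}\setminus Z$ we have
\[
\cC(k,u)\geq\frac{c_0}2(g-dx^2)+(R-C)\,dx^2-\frac{c_0}8\,g,\qquad R\geq\frac{C_3c}{5s^2}.
\]
On the rest of $X\setminus Z$, the estimates \eqref{eq:step3} and \eqref{eq:bonus} give $\cC(k,u)\geq\frac78c_0\,g$. We fix $s<1/8$ so small that $\cC(k,u)$ is positive definite on all of $X\setminus Z$.

\smallskip
By Lemma \ref{lem:var}, for all small $\epsilon>0$ the metric
\[
g_\epsilon=(1+\epsilon u)^2dt^2+g+2\epsilon k
\]
has negative definite curvature operator on the compact set $X\setminus Z$.

\subsection{The metric near the ramification locus}\label{sec:fill}

Fix a block, and from now on let $B$ denote the part $\{|x|<s,\ |t|<1\}$ of the cone. On $B\times H$ we have
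\begin{equation}\label{eq:form}
g_\epsilon=E_0^2\,dx^2+(1+\epsilon\chi U)^2dt^2+\cosh^2(x)\,(1+2\epsilon\phi)\,g_H,\qquad E_0=(1+2\epsilon R\psi)^{1/2}.
\end{equation}
Here $\phi$ is the sum of a function on $H$ and of a linear combination of $\beta_0$ and the $\beta_p$. The coefficients are nonnegative smooth functions on $H$, and the coefficient of $\beta_0$ is at least $1/2$. Recall also that
\begin{equation}\label{eq:recall}
\phi''\geq c_0/2,\qquad|\chi\,xU_x|\leq c_0/8 .
\end{equation}
We modify the three ingredients of \eqref{eq:form} on a compact subset of $B$. Put
\[
\delta=\epsilon^{2/3},\qquad\text{so that}\qquad\epsilon/\delta\to0\quad\text{and}\quad\delta^2=o(\epsilon).
\]
The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\epsilon\to0$, with all previous choices fixed.

\smallskip\noindent{\bf Claim 1.} \emph{There is a smooth metric $g_B$ of negative curvature on $B$ which agrees with the first two terms of \eqref{eq:form} outside $\{|x|\leq3\delta\}$ and near $|t|=1$.}

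\smallskip\noindent\emph{Proof of Claim 1.}
Put $m=\int_0^wR$, so that $U+m|x|$ is smooth. The kink of $U$ produces positive curvature along the prongs, and we shall move this curvature to the apex.

Let $\kappa$ be a smooth even convex function with $\kappa(x)=|x|$ for $|x|\geq1$. Replacing $|x|$ by $\delta\kappa(x/\delta)$ turns $U$ into a smooth even function $U_\delta$ with
\[
(U_\delta)_{xx}=R-m\varrho,\qquad\varrho(x)=\delta^{-1}\kappa_{xx}(x/\delta).
\]
Put $a(t)=m\int_{|t|}^1(\tau-|t|)\chi(\tau)\,d\tau$. This function vanishes near $|t|=1$ and satisfies $a''=m\chi$ for $t\neq0$. Smooth its kink at $0$ in the same way, obtaining $a_\delta$. On the $(x,t)$-plane define $\hat g=E^2dx^2+N^2dt^2$ by
\[
E=E_0\,(1+\epsilon a_\delta\varrho),\qquad N=1+\epsilon\chi U_\delta+\epsilon^2\chi a_\delta\int_{-\delta}^x(U_\delta)_x\,\varrho\,dx .
\]
The integrand is odd, so nothing has changed for $|x|\geq\delta$. By construction $N_x/E=\epsilon\chi(U_\delta)_x/E_0$. Outside the square $\{|x|,|t|\leq\delta\}$, the curvature $\hat K$ of $\hat g$ therefore satisfies
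\begin{align*}
-EN\hat K=(E_t/N)_t+(N_x/E)_x&=\epsilon(R\psi''+m\chi\varrho)+\epsilon\chi(R-m\varrho)+O(\epsilon^2/\delta)\\
&=\epsilon R\,(\psi''+\chi)+o(\epsilon)>0 .
\end{align*}
In the coordinates $(x/\delta,t/\delta)$, the metric $\delta^{-2}\hat g$ converges smoothly on compact sets to the Euclidean metric. Lift $\hat g$ to $B$ and put
\[
g_B=e^{2\omega(r/\delta)}\Big(g_{\rm cone}+\big(1-\zeta(r/\delta)\big)(\hat g-g_{\rm cone})\Big).
\]
By \eqref{eq:cone}, this metric is smooth, and for small $\epsilon$ it is negatively curved on $\{r\leq2\delta\}$. For $r\geq2\delta$ its curvature is $e^{-2\omega}(\hat K-\hat\Delta\omega)$. The bound following \eqref{eq:cone} gives $\delta^2\hat\Delta\omega\geq q/2\geq0$ there. Hence the curvature is negative everywhere.\hfill$\blacksquare$

\smallskip
For $r\geq3\delta$ we have $g_B=\hat g$. The Christoffel symbols of $\hat g$ are $O(\epsilon)$, except that in the strip $\{|x|\leq\delta\}$
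\begin{equation}\label{eq:chris}
\Gamma^x_{xx}=O(\epsilon/\delta^2),\qquad\Gamma^x_{xt},\ \Gamma^t_{xx}=O(\epsilon/\delta).
\end{equation}
Consider a fixed smooth function on the complement of the apex whose $x$-derivative vanishes on the prongs. By \eqref{eq:chris}, its Hessian for $g_B$ converges to its flat Hessian, uniformly away from the apex. This applies to $r$, $\beta_0$ and $\beta_p$.

\smallskip\noindent{\bf Claim 2.} \emph{There is $r_0\in(0,s/4)$ with the following property. For small $\epsilon$, the functions $\beta_0,\beta_p$ can be changed on a compact subset of $\{r<r_0\}$ so that they are smooth on $B$, have uniformly bounded values and gradients, and have Hessians at least $1$ on $\{r\leq r_0\}$.}

\smallskip\noindent\emph{Proof of Claim 2.}
For small $\epsilon$, the disc $\{r\leq s/2\}$ is negatively curved and has strictly convex boundary. So squared distance functions on it are smooth and have Hessian at least $2$. Its distance function converges uniformly to that of the flat cone.

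Let $d_p$ be the distance to the point with $r=\rho:=s/4$ on the prong $p$, and let $d_0$ be the distance to the apex. Put $I_0=d_0^2$ and $I_p=(d_p^2-\rho^2)/\rho$. These functions have Hessian at least $2$. They converge uniformly to
\[
I_0^\infty=r^2,\qquad I_p^\infty=-2r\cos(\min\{|\theta-\theta_p|,\pi\})+r^2/\rho .
\]
By \eqref{eq:b}, there are $r_0,c_1,c_2>0$ such that $c_1r\leq\beta_p-I_p^\infty\leq c_2r$ for $r\leq r_0$, and the same holds for the index $0$. Fix $\nu<c_1r_0/4$ and replace $\beta_p$ on $\{r\leq r_0\}$ by a regularized maximum of $\beta_p$ and $I_p+\nu$. We use a regularization which agrees with the maximum where the two functions differ by at least $\nu/4$. For small $\epsilon$, the result equals $I_p+\nu$ on $\{r\leq\nu/(2c_2)\}$ and equals $\beta_p$ on $\{r\geq2\nu/c_1\}$. A regularized maximum preserves common lower bounds on Hessians and common upper bounds on gradients.\hfill$\blacksquare$

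\smallskip
From now on $\phi$ is formed with the modified functions. Then $\Hess_B\phi\geq\frac12\geq c_0/2$ on $\{r\leq r_0\}$.

Next we make the factor $\cosh x$ constant near the apex. Define $f_\delta(x)$ by
\[
\partial_xf_\delta=\big(1-\zeta(x/3\delta)\big)\sinh x,\qquad f_\delta=\cosh x\quad\text{for }|x|\geq6\delta .
\]
This function is convex, is constant for $|x|\leq3\delta$, and differs from $\cosh x$ by $O(\delta^2)$. With $\eta(t)=\zeta(4t/r_0)$ put
\[
f=\cosh x+\eta\,(f_\delta-\cosh x),\qquad G=(1+2\epsilon\phi)^{1/2},\qquad F=fG .
\]
The function $f$ is constant on $\{r\leq3\delta\}$, so $F$ is smooth on $B\times H$. The metric $g_B+F^2g_H$ agrees with \eqref{eq:form} near the boundary of $B\times H$.

\smallskip\noindent{\bf Claim 3.} \emph{For small $\epsilon$ we have $\Hess_BF\geq\frac18c_0\,\epsilon\,g_B$.}

\smallskip\noindent\emph{Proof of Claim 3.}
Since $d_B\phi$ is bounded,
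\begin{equation}\label{eq:hessF}
\Hess_BF=G\Hess f+\frac{\epsilon f}G\Hess_B\phi+df\otimes d_BG+d_BG\otimes df+O(\epsilon^2).
\end{equation}

Suppose first that $|x|\leq6\delta$ and $r\leq r_0$. If $r\leq3\delta$, then $\Hess f=0$. Otherwise we have
\[
f_{xx}\geq1-\eta,\qquad f_{xt}=O(\delta|\eta'|),\qquad f_t,f_{tt}=O(\delta^2),\qquad f_x=O(\delta),
\]
and $f_x=(1-\eta)\sinh x$ in the strip $\{|x|\leq\delta\}$. By \eqref{eq:chris}, the entries of $\Hess f$ satisfy
\[
(xx)\geq\tfrac12(1-\eta)-o(\epsilon),\qquad(xt)=O\big(\delta|\eta'|+\epsilon(1-\eta)\big)+o(\epsilon),\qquad(tt)=o(\epsilon).
\]
As $1-\eta$ is nonnegative with bounded second derivative, we have $(\eta')^2=O(1-\eta)$. Hence $\Hess f\geq-o(\epsilon)$. The terms of \eqref{eq:hessF} which involve $df$ are $O(\epsilon\delta)$. Thus $\Hess_BF\geq(c_0/2-o(1))\epsilon$.

In the remaining region we have $f=\cosh x$. By \eqref{eq:chris} and \eqref{eq:recall}, the entries of $\Hess f$ satisfy
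\[
(xx)\geq1-o(1),\qquad(xt)=O(\epsilon),\qquad(tt)=\epsilon\chi(U_\delta)_x\sinh x+o(\epsilon)\geq-c_0\epsilon/4 .
\]
The terms of \eqref{eq:hessF} which involve $df$ are $O(\epsilon)$ and have no $(tt)$-entry. For $r\leq r_0$ we have $\Hess_B\phi\geq c_0/2$. For $r\geq r_0$ the Hessian of $\phi$ is bounded, and its $(tt)$-entry is at least $c_0/2-o(1)$. In both cases $\Hess_BF$ is bounded below by a matrix with $(xx)\geq\frac12$, $(xt)=O(\epsilon)$ and $(tt)\geq(c_0/4-o(1))\epsilon$. The claim follows.\hfill$\blacksquare$

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Use the metric $g_\epsilon$ on $X\setminus Z$ and the metrics $g_B+F^2g_H$ on $Z$. Together they form a smooth metric on $X$. It remains to apply Lemma \ref{lem:twist} on $Z$.

The first diagonal block is negative by Claim 1, and it is not coupled to the others. The second is at most $-c_0\epsilon/16$ by Claim 3, since $F\leq2$. On each leaf $\{b\}\times H$, the metric $F^2g_H$ is $O(\epsilon)$-close in $C^2$ to $f^2g_H$. So the third block is at most $-1/2$. Finally $d_Hd_B\log F=d_Hd_B\log G=O(\epsilon)$, because the modified model functions have bounded gradients. The square of the off-diagonal block is thus $O(\epsilon^2)$, while the product of the last two diagonal bounds is a fixed multiple of $\epsilon$. For small $\epsilon$ the curvature operator is negative definite. This completes the proof of Theorem \ref{thm:metric}, and with it the proof of Theorem \ref{thm1}.
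\end{proof}

\end{document}
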